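\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{closureProblem}{Closure Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\CSp}{CSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\alt}{alt}

\begin{document}
\title{$G$-structures and the Eliashberg--Gromov theorem}
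\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Eliashberg--Gromov theorem, a diffeomorphism that is a uniform limit of symplectomorphisms is symplectic. We prove the same for integrable $G$-structures, where $G$ is a connected real algebraic group, reducible or not, of finite or infinite type. There is one restriction, and it concerns only composition factors on which $G$ acts as the whole of $\GL^+$. It is vacuous for all unipotent, semisimple and perfect groups. No bound on derivatives is assumed.

The proof reduces the structure group along a composition series, by slicing and by averaging.
\end{abstract}
\maketitle
\tableofcontents

\section{A topological side to the equivalence problem}\label{intro}

Cartan's method compares geometric structures by differentiating them. For a structure of finite type the process ends. Blaom \cite{Blaom} has shown, under regularity hypotheses, that the outcome is a Lie algebroid with a connection whose parallel sections are the infinitesimal symmetries. Structures of infinite type lie outside that theory. Their equivalences depend on arbitrary functions, and may be uniformly close to the identity while having enormous derivatives. We ask whether the property of being an equivalence nevertheless survives a uniform limit.

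This section states the problem and our answer. Sect.\,\ref{outline} describes the method and says what it leaves undone. Results are referred to by the number of the subsection containing them.

\subsection{The closure problem}
Let $V$ be a finite-dimensional real vector space and $G\subset\GL(V)$ a closed subgroup. A $G$-structure on a manifold is \emph{integrable} if it is defined by an atlas whose transition maps have derivative in $G$. Foliations, volume forms, and complex and symplectic structures are examples. So is any tensor field with constant coefficients in suitable charts. In such charts the equivalences are the diffeomorphisms $\varphi$ with $D\varphi\in G$.

\begin{closureProblem}
Suppose that a diffeomorphism is a locally uniform limit of equivalences of $G$-structures. Decide whether it is an equivalence.
\end{closureProblem}

When the answer is yes, one may define a homeomorphism to preserve the structure if it is such a limit, without conflict with the smooth notion.

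\subsection{Known cases}
The answer is yes if $G$ is defined by linear equations, and also for volume forms and Riemannian metrics. For $G=\Sp(V)$ it is the theorem of Eliashberg and Gromov \cite{Eliashberg,Gromov85}, \cite[\S3.4.4]{Gromov86}, which is the starting point of $C^0$ symplectic topology.

Analogues have been obtained one geometry at a time. M\"uller and Spaeth \cite{MS} give a proof for contact structures, Joksimovi\'c \cite{Joksimovic} treats Poisson structures, and Tchuiaga and Balibuno \cite{TB} consider locally conformally symplectic ones. In finite type, Frances and Melnick \cite{FM} treat parabolic geometries. We know of no published result for a general class of structure groups of infinite type.

\subsection{The main theorem}\label{main}
By an \emph{algebraic group} we mean the identity component, in the usual topology, of a real algebraic subgroup of $\GL(V)$. If $E$ is a composition factor of the $G$-module $V$, then $G_E$ denotes the group induced on $E$.

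\begin{definition}
A composition factor $E$ is \emph{tied} if $G_E=\GL^+(E)$, but the elements of $G$ acting trivially on all the other factors induce a smaller group on $E$.
\end{definition}

\begin{theorem}
Let $G\subset\GL(V)$ be an algebraic group with no tied factor. Let $\varphi_j$ be smooth embeddings of an open subset of $V$ into $V$, with $D\varphi_j\in G$ everywhere, converging locally uniformly to $\varphi$. If $\varphi$ has an invertible derivative at a point $z$, then $D\varphi(z)\in G$.
\end{theorem}

The hypothesis holds whenever $G$ has no non-trivial algebraic homomorphism to $\R_{>0}$. It therefore holds for \emph{every} unipotent group, every semisimple group and every perfect group, in any representation. It also holds for all irreducible groups, for the parabolic subgroups of $\GL(V)$, and for the stabilizer of a two-form or bivector of any rank. Nothing is assumed about the unipotent radical of $G$, whose equations can couple the blocks of $D\varphi$ non-linearly to any depth.

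\subsection{Consequences for manifolds}
\begin{corollary}
Let $G$ be as in Theorem \ref{main}. A diffeomorphism that is a locally uniform limit of equivalences between two integrable $G$-structures is an equivalence. The same holds for tensor fields that have constant coefficients in suitable charts, provided the identity component of their linear stabilizer has no tied factor.
\end{corollary}
\begin{proof}
Apply the theorem in charts. The stabilizer of a tensor has finitely many components. So on a ball, after passing to a subsequence and composing with a fixed element of the stabilizer, all derivatives lie in the identity component.
\end{proof}

\section{An outline of the method}\label{outline}

\subsection{The difficulty}\label{difficulty}
A map with derivative in $G$ is triangular with respect to a composition series of $V$. Its diagonal blocks can be treated with Cartan's list of irreducible groups of infinite type, together with the Eliashberg--Gromov theorem. The trouble lies in the equations that involve the other blocks.

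These equations contain products of derivatives. Even when such a product is a minor, it is not continuous under uniform convergence. For example, the maps
\[
(x_1,x_2)\mapsto j^{-1/2}(x_2\cos jx_1,\ \sin jx_1)
\]
tend to zero locally uniformly, while their Jacobians tend weakly to $-\frac12$. This is the effect known in rough path theory as L\'evy area. We must show that the group structure prevents it from contributing.

\subsection{Slicing}
Suppose that $G$ contains $\GL^+(E)$, $\SL(E)$ or $\Sp(E)$, acting on one factor $E$ and trivially on the others. The corresponding block of $D\varphi_j$ then obeys no bound, and we remove $E$ by restricting to a transverse slice.

In the symplectic case the sliced map violates its equations by an area term. Gromov's intersection theorem for exact Lagrangian submanifolds shows that a uniformly small shear repairs this.

\subsection{Averaging}
When no such factor remains, we reduce $G$ successively to the pointwise stabilizers $K$ of larger and larger invariant subspaces. At each stage we have maps whose derivative lies in $K$ up to a factor tending uniformly to the identity. To pass to the next stage we average over the next block of variables.

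Only one quadratic term obstructs this. Most of it is negligible by elliptic estimates. The rest is again a symplectic area. We write it as the exterior derivative of a small one-form, and adjoin that form as a new dependent variable. Thus reduction alternates with something like prolongation, as it does in Cartan's method.

\subsection{Limitations}
We do not solve the closure problem for all structures. Non-integrable $G$-structures are not treated, so the contact and Poisson theorems cited above are not special cases of ours. The symplectic theorem is used, not reproved.

We do not know whether tied factors must be excluded. Along such a factor the Jacobian need not have bounded derivatives, and the integration by parts \eqref{parts} is then unavailable.

\subsection{Paper outline}
Sect.\,\ref{prelim} collects preliminaries and deals with the diagonal blocks. Slicing is carried out in Sect.\,\ref{slicing} and averaging in Sect.\,\ref{averaging}. Sect.\,\ref{quadratic} disposes of the quadratic term and completes the proof. Two elementary lemmas are left to an appendix.

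\section{Preliminary notions}\label{prelim}

\subsection{Algebraic groups}\label{groups}
We use the following standard facts. An algebraic group has a Levi decomposition $G=R\ltimes U$, where $R$ acts completely reducibly and $U$ acts trivially on composition factors. The logarithm of a unipotent element of $G$ lies in the Lie algebra $\g$. The image of $G$, or of a subgroup of $G$ defined by algebraic equations, under an algebraic representation is closed. In particular, elements of such an image near the identity have lifts near the identity, depending smoothly on them.

Fix an $R$-invariant splitting $V=E_1\oplus\dots\oplus E_m$ whose partial sums $E_1\oplus\dots\oplus E_i$ form a composition series for $G$. Given $E=E_i$, we write
\[
Y=E_1\oplus\dots\oplus E_{i-1},\qquad W=Y\oplus E,\qquad F=E_{i+1}\oplus\dots\oplus E_m\cong V/W.
\]
Let $\Delta(g)\in\R_{>0}^m$ list the determinants of $g$ on the factors. The split part of the centre of $R$ acts on each $E_i$ by positive scalars, and has the same image under $\Delta$ as $G$. Consequently:
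\begin{equation}\label{torus}
\text{\emph{If $g$ is a positive scalar on each $E_i$ and $\Delta(g)\in\Delta(G)$, then $g\in G$.}}
\end{equation}

\subsection{Tame, wild and free factors}\label{types}
An irreducible complex linear Lie algebra is of finite type unless its derived algebra is $\mathfrak{sl}$ or $\mathfrak{sp}$ in the standard representation. This is a theorem of Cartan; see \cite{GQS}. Hence, if $G_E\ne\GL^+(E)$, one of the following holds:
\begin{enumerate}
\item[(i)] $G_E$ commutes with a complex structure on $E$.
\item[(ii)] $G_E$ is of finite type: local vector fields with derivative in $\g_E$ are polynomials of bounded degree.
\item[(iii)] $\dim E\ge2$ and $G_E$ is $\SL(E)$ or $\Sp(E)$, or $\dim E\ge4$ and $G_E$ is $\CSp(E)=\R_{>0}\Sp(E)$.
\end{enumerate}
In case (iii), a map with derivative in $G_E$ has locally constant Jacobian. Exactly one simple factor $S$ of $R$ then acts non-trivially on $E$. When $\dim E=2$ we regard $\SL(E)$ as a symplectic group.

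We call $E$ \emph{wild} if (iii) holds and $S$ acts trivially on $F$, and \emph{free} if $S$ acts trivially on $Y$ as well. A factor with $G_E\neq\GL^+(E)$ that is not wild is \emph{tame}.

\begin{lemma}
In case (iii), let $N$ be a normal subgroup of $G$ acting trivially on some factor on which $S$ acts non-trivially. Then $N$ acts on $E$ by scalars.
\end{lemma}
\begin{proof}
The image of $N$ in $G/U\cong R$ is normal and does not contain $S$, so it commutes with $S$. The $S$-module $E$ is absolutely irreducible.
\end{proof}

\subsection{$G$-sequences}\label{sequences}
All sequences of maps below are defined on convex open sets that eventually contain any given compact set. We write $o(1)$ for a quantity tending to zero uniformly on compact sets. We pass to subsequences freely and often omit the index $j$.

A \emph{$G$-sequence} is a sequence of smooth maps $\varphi_j$ with $D\varphi_j\in G$, eventually injective on each compact set, such that $\varphi_j=L+o(1)$ for some $L\in\GL(V)$. Let $\LL(G)$ be the set of these limits $L$. It is stable under left and right multiplication by $G$. To prove Theorem \ref{main} it suffices to show that
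\[
\LL(G)=G.
\]
Indeed, take $z=\varphi(z)=0$ there. If $r_i\to0$ and $j_i\to\infty$ fast enough, then $r_i^{-1}\varphi_{j_i}(r_i\,\cdot\,)$ is a $G$-sequence with limit $D\varphi(0)$.

A map with derivative in $G$ induces a map on each quotient $V/Y=E\oplus F$, of the form
\[
(v,x)\mapsto(\psi_x(v),\chi(x)).
\]
We call the $\psi_x$ its \emph{leaf maps} for $E$.

The maps induced on $V/Y$ by a $G$-sequence are eventually injective on compact sets. For if two cosets of $Y$ are sent into the same coset, then by degree theory the images of large bounded pieces of them overlap. So the leaf maps are injective too. Conversely, a triangular map with injective leaf maps is injective.

\subsection{The diagonal blocks}\label{blocks}
Call a function on $E$ \emph{polyharmonic} if it is annihilated by a certain power of a Laplacian, both fixed once and for all in terms of $G_E$. By interior estimates, polyharmonic functions that are sums of terms $o(1)$ and first derivatives of terms $o(1)$ tend to zero with all their derivatives.

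\begin{lemma}
Consider a $G$-sequence with limit $L$, and a factor with $G_E\ne\GL^+(E)$. Then $\det D\psi_x=\det L_E+o(1)$. If $E$ is tame, then $D\psi_x\to L_E$ with all $v$-derivatives, uniformly on compact sets, and the components of $(\partial_x\psi_x)\circ\psi_x^{-1}$ are polyharmonic.
\end{lemma}
\begin{proof}
In case (i) everything is holomorphic in $v$.

In case (ii), the vector fields $(\partial_x\psi_x)\circ\psi_x^{-1}$ have derivative in $\g_E$. They therefore lie in a finite-dimensional space of polynomial fields, on which the leaf maps act by push-forward. These operators are bounded. Otherwise we could find leaf maps $\psi_j$ converging to an invertible affine map, and fields $X_j\to0$ with $\psi_{j*}X_j\to X\ne0$. Since $\psi_j$ conjugates the flow of $X_j$ to that of $\psi_{j*}X_j$, the flow of $X$ would be trivial on an open set. Now the identity $\partial_i\psi=(\psi_*\partial_i)\circ\psi$ bounds all derivatives of $\psi$, and convergence follows.

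In case (iii) the Jacobian is constant in $v$. It converges because the volume of the image of a ball does. If $E$ is also tame, apply Lemma \ref{types} to the kernel of the action on $V/W$. It shows that $D\psi_x$ is independent of $v$ up to a scalar. Hence $\psi_x$ is affine.
\end{proof}

\subsection{Two results from symplectic topology}\label{symplectic}
We shall use the following.
\begin{enumerate}
\item[(EG)] If symplectic embeddings of a ball of $\R^{2d}$ into $\R^{2d}$ converge locally uniformly to a linear map, then that map is symplectic \cite{Eliashberg,Gromov85}; see \cite[\S2.2]{HZ}.
\item[(Gr)] A closed, embedded, exact Lagrangian submanifold of the cotangent bundle of a torus meets the zero section \cite[\S2.3]{Gromov85}.
\end{enumerate}

\section{Slicing}\label{slicing}

\subsection{The shape of $G$}\label{shape}
In this section $G$ has no tied factor, and $E$ is a factor such that either
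\begin{enumerate}
\item[(a)] $G_E=\GL^+(E)$; or
\item[(b)] $E$ is free, and $G$ induces $\GL^+$ on no factor.
\end{enumerate}
Let $Z=Y\oplus F$. In case (a) put $S=\GL^+(E)$. In both cases $S\subset R$ acts trivially on $Z$, and decomposing under $S$ gives
\[
\g=\mathfrak s\oplus\g_1\oplus\g_0.
\]
Here $\g_1$ consists of pairs $(q,p)\in\Hom(E,Z)\oplus\Hom(Z,E)$, and $\g_0\subset\End Z\oplus\R\,\mathrm{id}_E$. The second summand is needed only if $G_E=\CSp(E)$.

Let $B\subset Y$ be spanned by the images of the maps $q$. Let $\Xi\subset Z^*$ be the smallest subspace with every $p$ in $E\otimes\Xi$. Both are $\g_0$-invariant, and $\Xi$ vanishes on $Y$. So $pq=0$, and $[\g_1,\g_1]\subset B\otimes\Xi$ commutes with $\g_1$. Writing $G_0$ for the connected group with Lie algebra $\g_0$, we conclude that $G$ consists of the matrices
\begin{equation}\label{form}
\begin{pmatrix}h(1+\frac12qp)&hqs\\ \lambda p&\lambda s\end{pmatrix},
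\qquad (h,\lambda)\in G_0,\quad(q,p)\in\g_1,\quad s\in S,
\end{equation}
with respect to $V=Z\oplus E$.

Let $G_Z\subset\GL(Z)$ be the algebraic group formed by the elements $h$. The Levi factor $R$ acts on $Z$ through $G_Z$, and in case (a) it is the product of $S$ and a group acting on $Z$ alone. Hence $G_Z$ has no tied factor. The rest of the section proves:

\begin{proposition}
If $\LL(G_Z)=G_Z$, then $\LL(G)=G$.
\end{proposition}

Let $\varphi(z,v)=(\varphi^Z(z,v),\psi_z(v))$ be a $G$-sequence with limit $L$. Linear conditions on derivatives pass to uniform limits. Therefore the off-diagonal blocks of $L$ satisfy $L_{ZE}\in B\otimes E^*$ and $L_{EZ}\in E\otimes\Xi$.

\subsection{The general and special linear cases}
Suppose that $S=\GL^+(E)$, or that $S=\SL(E)$ and $\dim E\ge3$. Then $E\not\cong E^*$. Hence $\g_1=(B\otimes E^*)\oplus(E\otimes\Xi)$ and $B\otimes\Xi\subset\g_0$. By \eqref{form}, $G$ is the set of all matrices with off-diagonal part in $\g_1$ and diagonal blocks in $G_Z$ and $S$.

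The maps $z\mapsto\varphi^Z(z,0)$ form a $G_Z$-sequence, their leaf maps being leaf maps of $\varphi$. So $L_{ZZ}\in G_Z$. Also $L_{EE}\in S$, by degree theory in the first case and by Lemma \ref{blocks} in the second. Thus $L\in G$.

\subsection{The symplectic case: Hamiltonians}\label{hamiltonians}
Now let $S=\Sp(E,\omega)$. Then $\g_1\cong E\otimes\mathcal D$ for a subspace $\mathcal D\subset B\oplus\Xi$, where $e\otimes(y,\xi)$ stands for $q=\omega(e,\cdot)\,y$ and $p=e\otimes\xi$. Put
\[
B_0=\mathcal D\cap B,\qquad T=(\mathcal D\cap\Xi)^\perp\subset Z.
\]
For $(y,\xi)\in\mathcal D$ and $f\in T$, set $\langle y,f\rangle=\xi(f)$. This defines a perfect pairing of $B/B_0$ with $T/\Xi^\perp$. For $(q,p)\in\g_1$ and $(h,\lambda)\in G_0$ it satisfies
\begin{equation}\label{pairing}
\langle qe,f\rangle=\omega(pf,e),\qquad \langle hy,hf\rangle=\lambda^2\langle y,f\rangle.
\end{equation}
The space $[\g_1,\g_1]$ is spanned by the elements $y\otimes\xi'+y'\otimes\xi$, with $(y,\xi)$ and $(y',\xi')$ in $\mathcal D$. It follows that:
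\begin{equation}\label{symmetric}
\text{\emph{If $m\in B\otimes\Xi$ and $\langle mf,f'\rangle$ is symmetric on $T$, then $1+m\in G_Z$.}}
\end{equation}

Write $D\varphi$ in the form \eqref{form}. By Lemma \ref{blocks}, $\lambda$ converges to a positive constant $\mu$. The action of $h$ on $Z/\Xi^\perp$ is the derivative of the map induced by $\varphi$ on $V/(\Xi^\perp\oplus E)$. So it is constant along $B\oplus E$, as is $\lambda$.

By \eqref{pairing}, the action of $h$ on $B/B_0$ is then constant along $B$. Thus $\varphi$ is affine along $B$ modulo $B_0$, and this action converges uniformly on compact sets to that of $L$. Using \eqref{pairing} again, the action of $h$ on $T/\Xi^\perp$ converges too, necessarily to that of $L$.

For $f\in T$ define
\[
H_f(z,v)=\big\langle\varphi^Z(z,v)-\varphi^Z(z,0),\,hf\big\rangle.
\]
We have just seen that $H_f=\langle L_{ZE}v,L_{ZZ}f\rangle+o(1)$. By \eqref{form} and \eqref{pairing},
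\[
d_vH_f=\omega(\partial_f\psi_z,\ D\psi_z\,\cdot\,).
\]
In particular $\partial_f(\psi_z^*\omega)=0$, so that $\lambda$ is constant along $T$. Moreover, for every curve $z(t)$ tangent to $T$, the suspension
\begin{equation}\label{suspension}
(v,t,\tau)\mapsto\big(\lambda^{-1}\psi_{z(t)}(v),\ t,\ \tau+\lambda^{-2}H_{\dot z(t)}(z(t),v)\big)
\end{equation}
is an embedding preserving $\omega+d\tau\wedge dt$. Taking $z(t)=tf$ and applying (EG), we obtain
\begin{equation}\label{limitrelation}
\mu^{-1}L_{EE}\in S,\qquad\langle L_{ZE}e,L_{ZZ}f\rangle=\omega(L_{EZ}f,L_{EE}e).
\end{equation}

This holds for every element of $\LL(G)$. Multiplying on the right by elements of $S$ and $\exp\g_1$, we arrange that $L_{EE}=\mu$ and $L_{EZ}=0$. Then \eqref{limitrelation} gives $L_{ZE}\in B_0\otimes E^*\subset\g_1$, and a multiplication on the left removes this block too. We may therefore assume that
\[
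L=\diag(L_Z,\mu),\qquad\lambda^{-1}\psi_z(v)=v+o(1),\qquad H_f=o(1)|f|.
\]

\subsection{An estimate for the area}\label{area}
Put $c(z)=\lambda^{-1}\psi_z(0)$, and let $\vartheta$ be a primitive of $\omega$ on $E$. The next lemma applies an argument of Benci and Sikorav \cite{Sikorav} to a Lagrangian suspension, for which see \cite{Polterovich}.

\begin{lemma}
For each compact subset of $Z$ there are $\epsilon_j\to0$ such that, for large $j$, every loop in that set tangent to $T$ satisfies
\[
\Big|\oint c_j^*\vartheta\Big|\le\epsilon_j\cdot\mathrm{length}.
\]
\end{lemma}
\begin{proof}
Parametrize the loop smoothly by $\R/\ell\mathbb Z$, with speed at most one and $\ell$ as close to its length as we please.

Fix a product of circles $\mathbb T\subset E$. Use action-angle coordinates to identify a neighbourhood of it with an open subset of $T^*\mathbb T$, with Liouville form $\vartheta'$. For large $j$, independently of the loop, \eqref{suspension} maps $\mathbb T\times\R/\ell\mathbb Z\times\{0\}$ to an embedded Lagrangian torus in $T^*(\mathbb T\times\R/\ell\mathbb Z)$. This torus is homotopic to the zero section. On it $|\tau|\le\epsilon_j$, where $\epsilon_j\to0$ is a bound for $\lambda^{-2}|H_f|$ with $|f|\le1$.

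Subtracting a suitable constant covector makes the torus exact. By (Gr), the $dt$-component of that covector has absolute value at most $\epsilon_j$. So the period of $\vartheta'+\tau\,dt$ on the image of $\{v_0\}\times\R/\ell\mathbb Z$ is at most $\epsilon_j\ell$ in absolute value, where $v_0\in\mathbb T$. The $E$-component of this curve stays in a small ball about $v_0$, so we may replace $\vartheta'$ by $\vartheta$.

Since \eqref{suspension} is symplectic, the period of $\vartheta+\tau\,dt$ on the image of $\{v\}\times\R/\ell\mathbb Z\times\{0\}$ does not depend on $v\in E$. At $v=0$ we have $H_f=0$, and the period is $\oint c^*\vartheta$.
\end{proof}

\subsection{Correcting the slice}
The map $c$ is constant along $\Xi^\perp$, and $\partial_fc=pf$ for $f\in T$. Apply Lemmas \ref{area} and \ref{primitive} on $Z/\Xi^\perp$, with a diagonal argument over compact sets. We obtain smooth one-forms along $T/\Xi^\perp$ that are $o(1)$ and have exterior derivative $c^*\omega$. Using the pairing, write them as $\langle\alpha(z),\cdot\,\rangle$, where $\alpha=o(1)$ takes values in $B$ and $D\alpha\in B\otimes\Xi$. Thus
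\[
\langle D\alpha\,f,f'\rangle-\langle D\alpha\,f',f\rangle=\omega(pf,pf'),\qquad f,f'\in T.
\]

The derivative of $z\mapsto\varphi^Z(z+\alpha(z),0)$ is $h(1+m)$, with $m=\frac12qp+D\alpha$. By \eqref{pairing} and the last display, $\langle mf,f'\rangle$ is symmetric. So this derivative lies in $G_Z$, by \eqref{symmetric}. The leaf maps are leaf maps of $\varphi$ composed with translations. We therefore have a $G_Z$-sequence with limit $L_Z$, and $L_Z\in G_Z$.

Multiplying by an element of $G_0$, we may now suppose that $L=\diag(1,\mu')$. By Lemma \ref{blocks}, $\Delta(L)\in\Delta(G)$. By \eqref{torus}, $L\in G$. This completes the proof of Proposition \ref{shape}.\qed

\section{Reduction by averaging}\label{averaging}

\subsection{The statement to be proved by induction}\label{reduction}
\begin{proposition}
Let $G\subset\GL(V)$ be an algebraic group and $Y$ a term of its composition series. Suppose that each factor of $V/Y$ is tame, or is wild and not free. Let $K\subset G$ be the pointwise stabilizer of $Y$. Let
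\[
\Phi_j(y,z)=(y+b_j(z),\Psi_j(z))
\]
be smooth maps of $V=Y\oplus V/Y$ converging locally uniformly to a linear map $L$, where $\Psi_j$ is a $G_{V/Y}$-sequence. If
\[
D\Phi_j=k_jC_j,\qquad k_j\in K,\qquad C_j=1+o(1),
\]
then $L\in G$.
\end{proposition}

No bound on $k_j$ is assumed. Using a local section of $\GL(V)\to K\backslash\GL(V)$, we may take $k_j$ and $C_j$ to be smooth.

The proof is by induction on $\dim V/Y$, for all $G$ and $V$ at once. It occupies this section and the next. If $V=Y$, then $L=1$. Otherwise let $E$ be the next factor, so that $V=Y\oplus E\oplus F$, and write
\[
\Phi(y,v,x)=\big(y+b(v,x),\ \psi_x(v),\ \chi(x)\big),\qquad A=\partial_v\psi_x,\qquad P=\partial_x\psi_x.
\]
Blocks of matrices are numbered $1,2,3$ accordingly. Note that $C$ is block triangular and is the identity on $Y$.

Two changes affect neither the hypotheses nor the conclusion. We may replace $\Phi$ by $\Phi\circ k^{-1}$ for a fixed $k\in K$. We may also move an element of $K$ of the form $1+o(1)$ from $k_j$ into $C_j$.

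\subsection{The diagonal block}\label{diagonal}
Let $K^1\subset K$ be the subgroup acting trivially on $W/Y$.

\begin{lemma}
We may assume that $L_{22}=1$, $A=1+o(1)$ and $k\in K^1$.
\end{lemma}
\begin{proof}
We first show that $A=L_{22}+o(1)$. If $E$ is tame, this is Lemma \ref{blocks}. If $E$ is wild, then $S$ acts non-trivially on $Y$, so $k_{22}$ is a scalar by Lemma \ref{types}. Its modulus converges because $\det A$ does, and its sign is constant along a subsequence. Hence $A=k_{22}C_{22}$ converges, necessarily to $L_{22}$.

The image of $K$ in $\GL(E)$ is closed, so it contains $L_{22}$. Now make the two changes just described.
\end{proof}

For fixed $x$, let $\nabla$ and $\dv$ denote the derivative and the divergence with respect to the \emph{target} variable $\psi_x(v)$. Thus $\nabla u=(\partial_vu)A^{-1}$. Fix an even test function $\rho\ge0$ on $E$ with integral one, and denote the average in the \emph{source} variable by
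\[
\overline u(x)=\int u(v,x)\rho(v)\,dv.
\]
The Jacobian $\det A$ is constant in $v$ if $E$ is wild, and has bounded $v$-derivative if $E$ is tame. In both cases $\nabla(\rho/\det A)$ is bounded. Integration by parts in the target variable therefore gives
\begin{equation}\label{parts}
\overline{(\nabla u)w}=o(1)\quad\text{whenever $u=o(1)$ and $w$, $\dv w$ are locally bounded.}
\end{equation}

\subsection{A normal form}\label{normal}
Let $K'\subset K^1$ be the pointwise stabilizer of $W$. Let $\n$ be the ideal of $\g$ consisting of its elements of the form
\[
a=\begin{pmatrix}0&q&r\\0&0&p\\0&0&0\end{pmatrix}.
\]
The kernel of the action of $K^1$ on $V/W$ is $\exp\n$. The subspace $\m=\g\cap\Hom(F,Y)$ is central in $\n$ and contains $[\n,\n]$. Let $\p\subset\Hom(F,E)$ be the space of all blocks $p$, and fix a complement $\p^c$.

If $E$ is wild, then $\p$ is an $S$-submodule of $E\otimes F^*$. Hence $\p=E\otimes\Xi$ for some $\Xi\subset F^*$, and we take $\p^c$ of the same form. (The notation of Sect.\,\ref{slicing} is no longer in force.)

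\begin{lemma}
We may assume that $L$ is the identity on $W$ and that
\[
D\Phi=k'(x)\exp\big(a(v,x)\big)\,C(v,x),
\]
where $k'\in K'$, $a\in\n$, $\overline a=o(1)$ and $C=1+o(1)$. We may also assume that $C_{33}$ is independent of $v$, and that $c:=C_{23}C_{33}^{-1}$ lies in $\p^c$.
\end{lemma}
No regularity in $x$ is claimed for the three factors, and none will be needed.

\begin{proof}
Since $k_{33}C_{33}=D\chi(x)$, we have $k_{33}(0,x)^{-1}k_{33}(v,x)=1+o(1)$. Lift this element to $K^1$ and move the lift into $C$. Then $k_{33}$ and $C_{33}$ are independent of $v$. Hence $k=k_0(x)\exp a$, with $k_0\in K^1$ and $a\in\n$. Because
\[
\log\big(\exp(-\overline a)\exp a\big)=a-\overline a-\tfrac12[\overline a,a],
\]
we may choose $k_0$ so that $\overline a=0$.

Let $q_0$ be the $(1,2)$-block of $k_0$. Comparing $(1,2)$-blocks gives $\nabla b=q_0+q+o(1)$. Up to a linear function of $x$, we have $b-L_{12}\psi_x=o(1)$. Averaging and using \eqref{parts}, we find $q_0=L_{12}+o(1)$.

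Taking the $(1,2)$-block is a homomorphism on $K^1$, with kernel $K'$ and closed image. So $L_{12}$ lies in that image. After composing $\Phi$ with a fixed element of $K^1$ we have $L_{12}=0$, and repeating the argument gives $q_0=o(1)$. Therefore $k_0=k'k''$, with $k'\in K'$ and $k''=1+o(1)$ in $K^1$. Conjugate $a$ by $k''$ and move $k''$ into $C$. We still have $\overline a=0$.

Finally, choose $a'=o(1)$ in $\n$ whose block $p'$ is the $\p$-component of $c$. Replace $C$ by $\exp(-a')C$ and $a$ by $a+a'+\frac12[a,a']$. The average of the last term lies in $\m$ and can be moved into $k'$.
\end{proof}

Comparing blocks in the normal form, we record that
\begin{equation}\label{blockeq}
q=\nabla u+o(1),\qquad PC_{33}^{-1}=k'_{23}(x)+p+c,
\end{equation}
where $u=b-L_{13}x=o(1)$. The second equation shows that $c$ is the $\p^c$-component of $PC_{33}^{-1}-k'_{23}$.

If $E$ is tame, it follows from Lemma \ref{blocks} that $c$ and $p$ are polyharmonic in the target variable. Hence $\nabla c=o(1)$.

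If $E$ is wild, each column of $c$ is a combination of columns of $P$ plus a constant, with coefficients depending on $x$ only. Now $\dv(Pf)=\partial_f\log\det A$ is independent of $v$. So each column of $c$ has constant divergence on each leaf, and this constant is $o(1)$ because $c$ is.

In both cases \eqref{parts} yields
\begin{equation}\label{twist}
\overline{qc}=o(1).
\end{equation}

\subsection{The averaged map}\label{average}
Define maps of $V=W\oplus F$ by
\[
\Phi'(w,x)=\big(w+(\overline b,\overline\psi)(x),\ \chi(x)\big).
\]
They converge to $L$, and $\chi$ is a $G_{V/W}$-sequence.

\begin{lemma}
Put $M=\frac12\overline{qp}\in\Hom(F,Y)$. Then, for some $e=o(1)$ in $\Hom(F,W)$,
\[
D\Phi'=k'\,(1+M+e)\diag(1,1,C_{33}).
\]
\end{lemma}
\begin{proof}
Both sides are the identity on $W$. The third column of $\exp(a)C$ is
\[
\begin{pmatrix}r+\frac12qp+qc+o(1)\\ p+c\\1\end{pmatrix}C_{33}.
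\]
The factors $k'$ and $C_{33}$ are independent of $v$. Now average, using $\overline a=o(1)$ and \eqref{twist}.
\end{proof}

Products of elements of $\Hom(F,W)$ vanish. So if $M=m+o(1)$ with $m\in\m$, then
\[
D\Phi'=k'(1+m)(1+o(1)),
\]
and the induction hypothesis, applied to $W$, gives $L\in G$. It remains to study $M$ modulo $\m$.

\section{The quadratic term}\label{quadratic}

For $a,a'\in\n$, put
\[
Q(a,a')=qp'\bmod\m\ \in\ \Hom(F,Y)/\m.
\]
This form is $G$-equivariant. It is symmetric, because $qp'-q'p=[a,a']\in\m$. So its radical contains every $a$ with $q=0$ and every $a$ with $p=0$. In particular we may regard $Q$ as a form on $\p$, and $M\equiv\frac12\overline{Q(p,p)}$ modulo $\m$.

\subsection{Tame factors}
A linear functional on $\n$ vanishing on the radical of $Q$ is both a function of $p$ and a function of $q$. Its value on $a(v,x)$ is therefore polyharmonic. By \eqref{blockeq}, it is also a linear function of $\nabla u$ up to $o(1)$. Hence it is $o(1)$.

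Thus $Q(p,p)=o(1)$, which completes the inductive step for tame $E$.

\subsection{Wild factors: the elliptic part}\label{elliptic}
From now on $E$ is wild, and $\p=E\otimes\Xi$. Project the values of $Q$ onto the $S$-invariant vectors and onto their $S$-invariant complement. Call the results $Q^0$ and $Q^1$, respectively.

\begin{lemma}
$\overline{Q^1(p,p)}=o(1)$.
\end{lemma}
\begin{proof}
The scalar components of $Q^1$ form an $S$-submodule of $E^*\otimes E^*\otimes\Xi^*\otimes\Xi^*$ containing no invariant vector. It is a sum of modules $\mathcal H\otimes s$. Here $\mathcal H$ is one of the non-trivial constituents of $E^*\otimes E^*$, namely:
\begin{itemize}
\item $\Sym^2E^*$;
\item $\Lambda^2E^*$, if $S$ acts as $\SL(E)$ and $\dim E\ge3$;
\item the primitive two-forms, if $S$ acts as $\Sp(E)$ and $\dim E\ge4$.
\end{itemize}
The tensor $s$ is symmetric in the first case and skew in the others. Write $s=\sum f_i\otimes f_i'$ with the least number of terms. Then the $f_i$ and the $f_i'$ are bases of the same subspace of $\Xi^*=F/\Xi^\perp$.

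For $h\in\mathcal H$ choose a functional $\sigma_h$ on $\Hom(F,Y)/\m$, linear in $h$, such that
\[
\sigma_hQ(p,p')=\sum_ih(pf_i,p'f_i').
\]
Choose $\xi_i\in\Xi$ dual to the $f'_i$, and take $p'=e\otimes\xi_i$. We get $\sigma_h(qe\otimes\xi_i)=h(pf_i,e)$. By \eqref{blockeq}, the functions $u_h=\sigma_h(u\otimes\xi_i)=o(1)$ then satisfy
\begin{equation}\label{gradient}
\nabla u_h=h(pf_i,\cdot\,)+o(1).
\end{equation}

For $w\ne0$, the covectors $h(w,\cdot\,)$ with $h\in\mathcal H$ span a space of dimension at least two, in each of the three cases. So $w\mapsto(h\mapsto h(w,\cdot\,))$ embeds $E$ in $\Hom(E,\mathcal H^*)$ as a subspace without elements of rank one. By Lemma \ref{korn}, $pf_i\to0$ in $L^2_{\rm loc}(E)$, uniformly for $x$ in compact sets. The same then holds for $pf_i'$, and the lemma follows.
\end{proof}

If $S$ does not act symplectically on $E$, then $Q^0=0$ and the inductive step is complete.

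\subsection{Wild factors: the symplectic part}\label{form1}
Let $S$ act as $\Sp(E,\omega)$. Then $Q^0(p,p)=\beta(p^*\omega)$ for a linear map
\[
\beta\colon\Lambda^2\Xi\to\Hom(F,Y)/\m.
\]
Define subspaces $\Xi_0\subset\Xi\subset\Xi_1\subset F^*$ as follows. Let $\Xi_0$ consist of those $\xi$ with $\beta(\xi\wedge\Xi)=0$, so that $\beta$ is defined on $\Lambda^2(\Xi/\Xi_0)$. Let $E\otimes\Xi_1$ be the space of $(2,3)$-blocks of all elements of $\g$.

All three subspaces are $G$-invariant. For $\Xi_1$ this follows by decomposing the image of $\g$ in $\End(V/Y)$ under $S$. The same decomposition shows that $\Xi_1^\perp$ is an invariant subspace of $V/Y$, whence $P\in E\otimes\Xi_1$. Put
\[
X=\Xi_0^\perp/\Xi_1^\perp,\qquad X^*=\Xi_1/\Xi_0.
\]

\begin{lemma}
The group $K'$ acts trivially on $X$. For each $f\in\Xi_0^\perp$ there are functions $u_f=o(1)$ such that $\omega(pf,\cdot\,)=\nabla u_f+o(1)$.
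\end{lemma}
\begin{proof}
Given $e\in E$ and $\xi\in\Xi_1$, choose $\eta\in\g$ with $(2,3)$-block $e\otimes\xi$, lying in the isotypic component of type $E$. Its $(2,2)$- and $(3,3)$-blocks vanish, so it takes values in $W$. For $k\in K'$,
\[
k^{-1}\eta k-\eta=\eta(k-1)
\]
is an element of $\n$ with $q=0$ and $p=e\otimes\xi(k_{33}-1)$. It lies in the radical of $Q$, and hence in that of $Q^0$. So $\xi(k_{33}-1)\in\Xi_0$, which is the first claim.

For the second, repeat the derivation of \eqref{gradient} for the components of $Q^0$, with $h=\omega$. The vectors $f_i$ that occur span $\Xi_0^\perp/\Xi^\perp$.
\end{proof}

\subsection{A new dependent variable}
For $f\in F$, let $\partial'_f$ be differentiation in $x$ along the vector field $(D\chi)^{-1}f$. These operators commute. Put
\[
\delta=\psi_x(v)-v-\overline\psi(x),\qquad\alpha(x)(f)=\overline{\omega(\delta,\partial'_f\delta)},\qquad f\in\Xi_0^\perp.
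\]
Both $\delta$ and $\nabla\delta$ are $o(1)$. Since $\partial'_f\delta=0$ for $f\in\Xi_1^\perp$, the smooth function $\alpha$ takes values in $X^*$, and
\[
m':=D\alpha\,C_{33}^{-1}\ \in\ X^*\otimes\Xi_1.
\]

Now $D\chi=k'_{33}C_{33}$, and $k'$ acts trivially on $X$. So for $f\in\Xi_0^\perp$, equation \eqref{blockeq} gives
\[
\partial'_f\delta=pf+c'f,\qquad c'=c-\overline p-\overline c=o(1),
\]
and $\dv(c'f)$ is locally bounded. By Lemma \ref{form1} and \eqref{parts}, the averages of $\omega(pf,\delta)$ and of $\omega(pf,c'f')$ are $o(1)$. It follows that $\alpha=o(1)$, and that
\[
\partial'_f\alpha(f')-\partial'_{f'}\alpha(f)=2\,\overline{\omega(\partial'_f\delta,\partial'_{f'}\delta)}=2\,\overline{\omega(pf,pf')}+o(1).
\]
Let $\alt\colon X^*\otimes\Xi_1\to\Lambda^2X^*$ be the surjection $(\alt m')(f,f')=(m'f)(f')-(m'f')(f)$. The last equation and Lemma \ref{elliptic} say that
\begin{equation}\label{compare}
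\alt m'=2\,\overline{p^*\omega}+o(1),\qquad M\equiv\tfrac12\beta(\overline{p^*\omega})+o(1)\pmod\m,
\end{equation}
where $\overline{p^*\omega}$ is regarded as an element of $\Lambda^2(\Xi/\Xi_0)\subset\Lambda^2X^*$.

Let $G$ act on $X^*$ by its natural action, multiplied by the character through which it scales $\omega$. Put $\tilde V=X^*\oplus V$. Define $\tilde\m\subset\Hom(F,X^*\oplus Y)$ to be the space of pairs $(m_1,m_2)$ with
\[
m_1\in X^*\otimes\Xi_1,\qquad \alt m_1\in\Lambda^2(\Xi/\Xi_0),\qquad m_2\equiv\tfrac14\beta(\alt m_1)\pmod\m.
\]
Since $G$ acts on $\p=E\otimes\Xi$ through its actions on the two factors, it preserves the isotypic decomposition of $\Sym^2\p$ under $S$. Hence $Q^0$ is $G$-equivariant, and $G$ normalizes $\tilde\m$. So
\[
\tilde G=G\cdot(1+\tilde\m)\subset\GL(\tilde V)
\]
is an algebraic group with Levi factor $R$. It preserves $X^*\oplus W$, and induces on the quotient the same group as $G$ does on $V/W$. In particular, each factor of that quotient is still tame, or wild and not free.

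Consider the maps
\[
\tilde\Phi(\zeta,w,x)=\big(\zeta+\alpha(x),\ \Phi'(w,x)\big)
\]
of $\tilde V$. They converge to $\diag(1,L)$. The element $k'$ fixes $X^*\oplus W$ pointwise. By \eqref{compare}, $(m',M)=\tilde m+o(1)$ with $\tilde m\in\tilde\m$. Lemma \ref{average} therefore gives
\[
D\tilde\Phi=k'(1+\tilde m)(1+o(1)).
\]
By the induction hypothesis, $\diag(1,L)=g\,(1+(m_1,m_2))$ for some $g\in G$ and $(m_1,m_2)\in\tilde\m$. Comparing blocks in $\Hom(F,X^*)$ gives $m_1=0$. Then $m_2\in\m$, and $L\in G$. This completes the proof of Proposition \ref{reduction}.\qed

\subsection{Proof of Theorem \ref{main}}
By \ref{sequences} it suffices to prove that $\LL(G)=G$. We argue by induction on $\dim V$.

If $G$ induces $\GL^+$ on some factor, or else has a free factor, apply Proposition \ref{shape} and the induction hypothesis for $G_Z$. Otherwise apply Proposition \ref{reduction} with $Y=0$, $K=G$ and $C_j=1$.\qed

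\appendix
\section{Miscellany}

\subsection{Small primitives}\label{primitive}
The following is the usual construction of a subsolution from an action potential.

\begin{lemma}
Let $\eta_s$ be one-forms on a closed ball, depending smoothly on a parameter $s$ in another closed ball. Suppose that $|\oint\eta_s|\le\epsilon\cdot\mathrm{length}$ for all loops and all $s$, where $\epsilon>0$. Then on any smaller concentric ball there are functions $f_s$, smooth jointly with $s$, such that $|\eta_s-df_s|\le3\epsilon$.
\end{lemma}
\begin{proof}
Fix $s$, and let $f(z)$ be the infimum of $\int\eta_s+\epsilon\cdot\mathrm{length}$ over paths from the centre to $z$. This is finite by hypothesis. For the segment from $z$ to $z'$ we have
\[
\Big|f(z')-f(z)-\int_z^{z'}\eta_s\Big|\le\epsilon|z'-z|.
\]
So $f$ is Lipschitz, and $|df-\eta_s|\le\epsilon$ almost everywhere. A mollification of $f$ satisfies this with $2\epsilon$, and with $3\epsilon$ for all nearby parameters. Now use a partition of unity in $s$.
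\end{proof}

\subsection{An inequality of Korn type}\label{korn}
\begin{lemma}
Let $\mathfrak a\subset\Hom(E,E')$ be a subspace without elements of rank one, and let $\Omega'\Subset\Omega\subset E$ be open sets. There is a constant $\kappa$ such that every smooth $u\colon\Omega\to E'$ satisfies
\[
\|Du\|_{L^2(\Omega')}\le \kappa\big(\|\operatorname{dist}(Du,\mathfrak a)\|_{L^2(\Omega)}+\|u\|_{L^2(\Omega)}\big).
\]
\end{lemma}
\begin{proof}
By compactness, $\operatorname{dist}(w\otimes\xi,\mathfrak a)$ is bounded below by a positive multiple of $|w||\xi|$. Multiply $u$ by a cut-off function and apply Plancherel's theorem.
\end{proof}

\end{document}
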